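\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hd}[1]{\vspace{4mm}\noindent\textbf{#1}}
\newcommand{\topic}[1]{\vspace{4mm}\noindent\textsc{#1}}
\newcommand{\rf}[1]{\vspace{2mm}\noindent\textsc{#1}}

\title{Why Simon's argument works for every $N$: finite susceptibility implies exponential decay in $O(N)$ ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If the spins of a classical ferromagnet lie on the unit sphere of $\R^N$ and if $N\le4$, an inequality of Aizenman and Simon (1980) shows that a summable two-point function decays exponentially. We remove the restriction on $N$. On every finite graph and for every $N\ge2$ we prove a Lebowitz inequality in the sense of quadratic forms, and deduce an inequality of Simon's type whose constant does not depend on $N$. It follows that on the tori of $\mathbb{Z}^d$ bounded susceptibility is equivalent to exponential decay, that the set of temperatures where this happens is open, and that at its boundary the susceptibility diverges and the correlations obey a power law lower bound. The tool is a property of quadratic forms on the Lorentz cone.
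\end{abstract}

\section{Introduction}
Let $V$ be a finite set, let $N\ge2$ and let $J_{ab}=J_{ba}\ge0$ for distinct $a,b\in V$. The $O(N)$ ferromagnet is the probability on the configurations $(\sigma_a)_{a\in V}$ of unit vectors of $\R^N$ given by
\begin{equation}\label{model}
\la f\ra=\frac1Z\int f(\sigma)\exp\Big(\sum_{\{a,b\}}J_{ab}\,\sigma_a\cdot\sigma_b\Big)\prod_{a\in V}d\sigma_a ,
\end{equation}
where $d\sigma_a$ is the uniform probability on the sphere. Writing coordinates as superscripts, define for any points of $V$, distinct or not,
$$G_{ab}=\la\sigma_a^1\sigma_b^1\ra,\qquad W(ab|cd)=\la\sigma_a^1\sigma_b^1\sigma_c^2\sigma_d^2\ra .$$
These numbers are nonnegative: expand the exponential and observe that every monomial has a nonnegative integral on the sphere. Also $G_{ab}\le G_{aa}=1/N$.

For $N\le4$ it is known that
\begin{equation}\label{old}
W(ac|bd)\le G_{ac}G_{bd}.
\end{equation}
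From this, Aizenman and Simon (1980) obtain for $B\subset V$, $x\in B$ and $y\notin B$
\begin{equation}\label{AS}
G_{xy}\le\sum_{a\in B,\ b\notin B}J_{ab}\,G_{xa}G_{by}.
\end{equation}
Iterating (\ref{AS}) on $\mathbb{Z}^d$ shows that a two-point function cannot be summable without decaying exponentially. The proofs of (\ref{old}) do not extend to $N\ge5$, and the same conclusion for these values of $N$ has, to our knowledge, remained open.

This paper proves that conclusion for all $N$. We show that (\ref{old}) always holds when both sides are read as quadratic forms in $(c,d)$, and we deduce that
\begin{equation}\label{new}
G_{xy}\le\sum_{a\in B,\ b\notin B}J_{ab}\Big(\sqrt{G_{xa}G_{by}}+\sqrt{G_{xb}G_{ay}}\Big)^2 .
\end{equation}
We do not prove (\ref{old}) or (\ref{AS}) themselves for $N\ge5$, but (\ref{new}) can be iterated just as well. Section 3 contains these inequalities and their consequences on $\mathbb{Z}^d$. Section 5 proves the property of the Laplace transform of (\ref{model}) on which they rest.

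\section{Some history of the problem}
\textsc{Simon's inequality.} Simon (1980) introduced inequalities like (\ref{AS}) for the Ising model, in the spirit of an argument of Hammersley (1957) for percolation. Lieb (1980) refined them, and Rivasseau (1980) extended the refinement to $N=2$. Aizenman and Simon (1980) reached $N=3,4$ by combining (\ref{old}) with a local Ward identity. We use their identity, which is (\ref{ward}) below, and Simon's iteration. Garban and de Montgolfier (2026, Appendix A) have recently adapted this argument to anisotropic models with $N=3,4$, and they point out that the correlation inequalities involved do not extend to $N\ge5$.

\topic{Four-point inequalities.} Inequality (\ref{old}) is a vector form of the inequality of Lebowitz (1974). For $N=3,4$ it is due to Dunlop (1976) and to Kunz, Pfister and Vuillermot (1976). They split the spin into two parts of dimension at most two and apply to each part the inequalities of Ginibre (1970). This is the origin of the bound $N\le4$.

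\topic{Zeros of the partition function.} The idea of deriving Gaussian inequalities from the Lee--Yang theorem is due to Newman (1975), and Dunlop (1979) developed it for $N=2$. Lieb and Sokal (1981) studied the zeros of vector models in tubes over cones, but for $N\ge3$ they needed a strong anisotropy. The isotropic theorem was known for $N\le3$; see Fr\"ohlich and Rodriguez (2012) for a survey. It has just been obtained for all $N$ and all graphs in the preprints arXiv:2612.44175 and arXiv:2612.50609, and we claim no priority for it. We need a version with independent complex fields in two directions, so we give a complete proof in Section 5. The inequality (\ref{ray}) that we draw from it is the Rayleigh inequality of the theory of stable polynomials (see Br\"and\'en (2007)).

\topic{Dimension two.} On $\mathbb{Z}^2$, exponential decay at all temperatures for $N\ge3$ is the subject of a recent preprint of OpenAI (2026); see also Ding, Huang and Yang (2026) for $N=3$. For $d\ge3$ there is a phase transition (Fr\"ohlich, Simon and Spencer (1976)), and this is where our Theorem 3.2 is of most interest.

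\section{Main results}
On $\R^N$ consider the quadratic form $q(u)=(u^1)^2-\sum_{\alpha\ge2}(u^\alpha)^2$ and the Lorentz cone $\Lambda=\{u\,;\ u^1>0,\ q(u)>0\}$. Let $E=(\R^N)^V$ and $C=\Lambda^V$. We write $D_v$ for the derivative in the direction $v\in E$. The entire function
\begin{equation}\label{F}
F(x)=\Big\la\exp\sum_{j\in V}\Big(ix_j^1\sigma_j^1+\sum_{\alpha\ge2}x_j^\alpha\sigma_j^\alpha\Big)\Big\ra
\end{equation}
is real on $E$, because of the symmetry $\sigma^1\mapsto-\sigma^1$. Corollary 5.3 below shows that
\begin{equation}\label{ray}
D_vF(x)\,D_{v'}F(x)\ \ge\ F(x)\,D_vD_{v'}F(x)\qquad(x\in E,\ \ v,v'\in\overline C).
\end{equation}

We also use the fact that an $O(N)$-invariant tensor of order four is a combination of the three pairings. Looking at the components of type $(1,1,2,2)$ identifies the coefficients:
\begin{equation}\label{tensor}
\la\sigma_a^\alpha\sigma_b^\beta\sigma_c^\gamma\sigma_d^\delta\ra
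=W(ab|cd)\,\delta_{\alpha\beta}\delta_{\gamma\delta}+W(ac|bd)\,\delta_{\alpha\gamma}\delta_{\beta\delta}+W(ad|bc)\,\delta_{\alpha\delta}\delta_{\beta\gamma}.
\end{equation}

\hd{Theorem 3.1} Consider the ferromagnet (\ref{model}) with any $N\ge2$.
\begin{enumerate}
\item For all $a,b\in V$ and all $t\in\R^V$, with no condition on the signs of the $t_c$,
\begin{equation}\label{quad}
\sum_{c,d}t_ct_d\,W(ac|bd)\le\sum_{c,d}t_ct_d\,G_{ac}G_{bd}.
\end{equation}
\item For all $a,b,c,d\in V$,
\begin{equation}\label{four}
\big|W(ac|bd)+W(ad|bc)-G_{ac}G_{bd}-G_{ad}G_{bc}\big|\le2\sqrt{G_{ac}G_{bd}G_{ad}G_{bc}}.
\end{equation}
\item For all $B\subset V$, $x\in B$ and $y\notin B$, inequality (\ref{new}) holds.
\end{enumerate}

\hd{Proof.} 1) Let $s_j=(\sigma_j^1+i\sigma_j^2)/\sqrt2$, and write $s(z)=\sum_jz_js_j$ and $\bar s(w)=\sum_jw_j\bar s_j$. By invariance under the rotations of the first two coordinates, a monomial in the $s_j$ and the $\bar s_j$ has mean zero unless it has as many factors of each kind. Furthermore $\la s_a\bar s_c\ra=G_{ac}$, and (\ref{tensor}) gives
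$$\la s_as_b\bar s_c\bar s_d\ra=W(ac|bd)+W(ad|bc).$$
Restrict $F$ to the subspace where $x_j^\alpha=0$ for all $\alpha\ge3$, with coordinates $z_j=(x_j^1-x_j^2)/\sqrt2$ and $w_j=(x_j^1+x_j^2)/\sqrt2$. Then
$$F=\la\exp(is(z)+i\bar s(w))\ra,$$
and $\partial/\partial z_a$ is a derivative in a direction of $\overline C$. At the point $z=0$, $w=t$, only one term of each exponential series survives:
$$F=1,\qquad\frac{\partial F}{\partial z_a}=-\la s_a\bar s(t)\ra=-\sum_ct_cG_{ac},$$
$$\frac{\partial^2F}{\partial z_a\partial z_b}=\frac12\la s_as_b\bar s(t)^2\ra=\sum_{c,d}t_ct_d\,W(ac|bd).$$
Thus (\ref{ray}) at this point is exactly (\ref{quad}).

2) Fix $a$ and $b$. By (\ref{quad}) the symmetric matrix
$$M_{cd}=G_{ac}G_{bd}+G_{ad}G_{bc}-W(ac|bd)-W(ad|bc)$$
is positive semidefinite. Since $W\ge0$ we have $M_{cc}\le2G_{ac}G_{bc}$. Now (\ref{four}) follows from $M_{cd}^2\le M_{cc}M_{dd}$.

3) Let $\mathcal{R}=\sum_{a\in B}(\sigma_a^1\,\partial/\partial\sigma_a^2-\sigma_a^2\,\partial/\partial\sigma_a^1)$, the generator of a simultaneous rotation of the spins of $B$. Let $\mathcal{H}$ be the exponent in (\ref{model}). Since the uniform measure is invariant, $\la\mathcal{R}f\ra=-\la f\,\mathcal{R}\mathcal{H}\ra$ for smooth $f$. Only the pairs separated by $B$ contribute to $\mathcal{R}\mathcal{H}$:
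$$\mathcal{R}\mathcal{H}=\sum_{a\in B,\ b\notin B}J_{ab}(\sigma_a^1\sigma_b^2-\sigma_a^2\sigma_b^1).$$
For $f=\sigma_x^2\sigma_y^1$ we have $\mathcal{R}f=\sigma_x^1\sigma_y^1$, and we obtain the Ward identity
\begin{equation}\label{ward}
G_{xy}=\sum_{a\in B,\ b\notin B}J_{ab}\big(W(xa|yb)-W(xb|ya)\big).
\end{equation}
Since $W\ge0$, each bracket is at most $W(xa|yb)+W(xb|ya)$. By (\ref{four}) this is at most $(\sqrt{G_{xa}G_{by}}+\sqrt{G_{xb}G_{ay}})^2$, which ends the proof.

\vspace{4mm}
We now take for $V$ the torus $(\mathbb{Z}/L\mathbb{Z})^d$ with $L\ge3$, with $J_{ab}=\beta$ if $a$ and $b$ are nearest neighbours and $J_{ab}=0$ otherwise. Denote by $|x|$ the distance from $x$ to $0$ induced by the maximum norm, and put
$$G_L(x)=G_{0x},\qquad\chi_L(\beta)=\sum_xG_L(x),\qquad\chi(\beta)=\sup_L\chi_L(\beta).$$
Let $\mathcal{M}$ be the set of $\beta\ge0$ such that $\chi(\beta)<\infty$.

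\hd{Theorem 3.2} Let $d\ge1$ and $N\ge2$.
\begin{enumerate}
\item For all $L$, $\beta$ and $x$,
$$G_L(x)\le2^{\,1-|x|/(1+16d\beta\chi_L(\beta))}.$$
Therefore $\beta\in\mathcal{M}$ if and only if $G_L$ decays exponentially, uniformly in $L$.
\item Let $\beta>0$ and let $G$ be the pointwise limit on $\mathbb{Z}^d$ of $G_L$ along some sequence $L\to\infty$. Either $G$ decays exponentially, or
\begin{equation}\label{shell}
\sum_{R\le|x|\le R+1}G(x)\ge\frac1{4d\beta}\qquad\text{for all integers }R\ge0.
\end{equation}
If $\beta\notin\mathcal{M}$, then (\ref{shell}) holds with $G$ replaced by $\limsup_LG_L$.
\item The set $\mathcal{M}$ is open in $[0,\infty)$ and contains $0$. There is $c=c(d,N)>0$ such that for $\beta\in\mathcal{M}$ and $\beta'\notin\mathcal{M}$
$$1+\beta\chi(\beta)\ge c\,|\beta-\beta'|^{-1/(2d+2)}.$$
\end{enumerate}
In particular, if $\beta_c=\inf([0,\infty)\setminus\mathcal{M})$ is finite, then $\beta_c\notin\mathcal{M}$, the lower bound of part 2 holds at $\beta_c$, and $\chi(\beta)\to\infty$ as $\beta\uparrow\beta_c$.

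\hd{Proof.} 1) For an integer $R\ge0$ let
$$\theta_L(R)=4d\beta\sum_{R\le|x|\le R+1}G_L(x).$$
Apply (\ref{new}) with $B=\{|x|\le R\}$, the point $0\in B$ and a point $y\notin B$. An edge $(a,b)$ leaving $B$ has $|a|=R$ and $|b|=R+1$, and each site has $2d$ neighbours. Hence
$$G_L(y)\le2\beta\sum_{(a,b)}\big(G_L(a)G_L(y-b)+G_L(b)G_L(y-a)\big)\le\theta_L(R)\max_{|u|\le R+1}G_L(y-u).$$
Since $|y-u|\ge|y|-R-1$ and $G_L\le1$, iteration gives for every $y$
\begin{equation}\label{iter}
G_L(y)\le\theta_L(R)^{\lfloor|y|/(R+1)\rfloor}.
\end{equation}
Let $R_0=1+\lfloor16d\beta\chi_L\rfloor$. We have $\sum_{R=0}^{R_0-1}\theta_L(R)\le8d\beta\chi_L\le R_0/2$. So $\theta_L(R)\le1/2$ for some $R\le R_0-1$, and (\ref{iter}) gives $G_L(y)\le2^{1-|y|/R_0}$.

2) If (\ref{shell}) fails for some $R$, then $\theta_L(R)$ tends to a limit smaller than $1$ along the sequence, and we pass to the limit in (\ref{iter}). If it fails for $\limsup_LG_L$, then $\theta_L(R)\le\theta<1$ for all large $L$, and (\ref{iter}) shows that $\chi_L$ is bounded.

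3) The second Griffiths inequality is not at our disposal, so we bound the derivative in $\beta$ from both sides. For a site $x$ and an edge $\{a,b\}$ put
$$W_1=W(0x|ab),\qquad W_2=W(0a|xb),\qquad W_3=W(0b|xa),$$
$$g_1=G_{0x}G_{ab},\qquad g_2=G_{0a}G_{xb},\qquad g_3=G_{0b}G_{xa}.$$
By (\ref{tensor}),
$$\frac{\partial G_{0x}}{\partial J_{ab}}=\la\sigma_0^1\sigma_x^1\;\sigma_a\cdot\sigma_b\ra-NG_{0x}G_{ab}=N(W_1-g_1)+W_2+W_3 .$$
Permuting the four points in (\ref{four}) gives $|W_j+W_k-g_j-g_k|\le2\sqrt{g_jg_k}$ whenever $j\ne k$. Adding two of these three relations and subtracting the third, we get
$$|W_1-g_1|\le\sqrt{g_1g_2}+\sqrt{g_1g_3}+\sqrt{g_2g_3}.$$
Also $0\le W_2+W_3\le2(g_2+g_3)$ and $g_1\le G_L(x)$. Summing over the edges,
\begin{equation}\label{der}
\Big|\frac{d}{d\beta}G_L(x)\Big|\le(N+2)\sum_{(a,b)}\Big(\sqrt{G_L(x)G_L(a)G_L(x-b)}+G_L(a)G_L(x-b)\Big),
\end{equation}
where $(a,b)$ now runs over all ordered pairs of neighbours.

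Let $\omega(x)=(1+|x|)^{-d-1}$. For neighbours $a,b$, one of $|a|$ and $|x-b|$ is at least $(|x|-1)/2$, and $\omega$ is summable on $\mathbb{Z}^d$. Therefore $\sum_{(a,b)}\omega(a)\omega(x-b)\le c_1\omega(x)$, with $c_1$ depending only on $d$. Define
$$K_L(\beta)=\max_xG_L(x)/\omega(x)^2\ \ge\ 1/N .$$
The right side of (\ref{der}) is at most $(N+2)(c_1K_L^{3/2}+c_1^2K_L^2)\,\omega(x)^2$, hence at most $c_2K_L^2\,\omega(x)^2$ with $c_2=c_2(d,N)$. As a maximum of finitely many smooth functions, $K_L$ is locally Lipschitz, and we have shown that $|K_L'|\le c_2K_L^2$ almost everywhere. So every $1/K_L$ is $c_2$-Lipschitz, and so is $\kappa=\inf_L1/K_L$.

If $\kappa(\beta)>0$, then $\chi(\beta)<\infty$ by summability of $\omega^2$. Conversely, if $\chi(\beta)<\infty$, part 1 gives $\kappa(\beta)\ge c_3(1+\beta\chi(\beta))^{-2d-2}$ with $c_3=c_3(d)>0$. Thus $\mathcal{M}=\{\kappa>0\}$ is open, and it contains $0$ since $\chi(0)=1/N$. Finally, for $\beta'\notin\mathcal{M}$ we have $\kappa(\beta)\le c_2|\beta-\beta'|$, which gives the stated inequality.

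\section{Comments}
\begin{enumerate}
\item The constants in Theorem 3.1, and in parts 1 and 2 of Theorem 3.2, do not depend on $N$. Theorem 3.1 involves no assumption on the graph or on the range of the interaction.

\item Inequality (\ref{quad}) would be an equality for Gaussian spins. Its validity for $t$ of arbitrary signs is what makes $M$ positive semidefinite, and so what turns an averaged bound into the pointwise bound (\ref{four}).

\item Adding the three versions of (\ref{four}) and using (\ref{tensor}) gives, for all $N\ge2$,
$$\la\sigma_a^1\sigma_b^1\sigma_c^1\sigma_d^1\ra\le2\,(G_{ab}G_{cd}+G_{ac}G_{bd}+G_{ad}G_{bc}).$$
This is Lebowitz's inequality up to a factor $2$. In the same way, (\ref{new}) loses a factor $4$ with respect to (\ref{AS}) when its two products are equal. We do not know how to remove these factors for $N\ge5$.

\item For $d\ge3$ the number $\beta_c$ is finite, by Fr\"ohlich, Simon and Spencer (1976). We do not prove that $\mathcal{M}$ is an interval, nor that long range order appears immediately above $\beta_c$. The exponent $1/(2d+2)$ is not expected to be optimal.
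\end{enumerate}

\section{The Lorentz cone: the operator $e^{-\mathcal{L}}$}
Say that a real polynomial $P$ on $E$ is \emph{stable} if it has no zero in $E+iC$. It then has no zero in $E-iC$ either, so $\tau\mapsto P(x+\tau y)$ has only real zeros when $x\in E$ and $y\in C$. By Hurwitz's theorem, a nonzero polynomial which is a locally uniform limit of stable polynomials is stable. For distinct $a,b\in V$ define
$$\Box_{ab}=\Big(\frac{\partial}{\partial x_a^1}+\frac{\partial}{\partial x_b^1}\Big)^2-\sum_{\alpha\ge2}\Big(\frac{\partial}{\partial x_a^\alpha}+\frac{\partial}{\partial x_b^\alpha}\Big)^2,\qquad
\mathcal{L}=\frac12\sum_{\{a,b\}}J_{ab}\Box_{ab}.$$

\hd{Proposition 5.1}
\begin{enumerate}
\item A stable polynomial satisfies (\ref{ray}).
\item If $H$ is stable and homogeneous of degree $m\ge1$, and if $e\in C$, then $H(e)\ne0$ and $D_eH$ is stable.
\item If $H$ is a stable quadratic form which is positive on $C$, then $\mathcal{L}H\ge0$.
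\end{enumerate}

\hd{Proof.} 1) Let $v,v'\in C$ and $z\in E+iC$. The zeros of $\tau\mapsto P(z+\tau v)$ lie in the open lower half plane, so $\mathrm{Im}\,(D_vP/P)(z)\le0$. Take $z=x+i\varepsilon v'$ with $P(x)\ne0$ and let $\varepsilon\downarrow0$. We get $D_{v'}(D_vP/P)(x)\le0$, which is (\ref{ray}). The remaining cases follow by continuity.

2) We have $i^mH(e)=H(ie)\ne0$. So $\tau\mapsto H(z+\tau e)$ is not constant, and the argument of 1) gives the strict inequality $\mathrm{Im}\,(D_eH/H)(z)<0$.

3) Fix $a,b$ and $\delta>0$. For $u\in\R^N$ let $h(u)$ be the value of $H$ at the point $x$ with $x_a=x_b=(1+\delta)u$ and $x_j=\delta u$ for the other $j$. Let $h(\cdot,\cdot)$ be the associated bilinear form, and let $(\epsilon_\alpha)$ be the canonical basis of $\R^N$. For every $u$ the polynomial $\tau\mapsto h(u+\tau\epsilon_1)$ has real zeros, so
$$h(u)\,h(\epsilon_1)\le h(u,\epsilon_1)^2 .$$
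If $u\in\Lambda$ these zeros are negative, so $h(u,\epsilon_1)>0$. A linear form which is positive on $\Lambda$ has its coefficient vector in $\overline\Lambda$. Therefore $\sum_{\alpha\ge2}h(\epsilon_\alpha,\epsilon_1)^2\le h(\epsilon_1)^2$, and the two inequalities together give $\sum_{\alpha\ge2}h(\epsilon_\alpha)\le h(\epsilon_1)$. Letting $\delta\downarrow0$ gives $\Box_{ab}H\ge0$.

\vspace{4mm}
The next theorem extends this statement on quadratic forms to all degrees. Recall that a real homogeneous polynomial $p$ is \emph{hyperbolic} with respect to $\bar e$ if $p(\bar e)\ne0$ and $\tau\mapsto p(X+\tau\bar e)$ has only real zeros for every real $X$. It is \emph{strictly} hyperbolic if these zeros are simple whenever $X\notin\R\bar e$. We use two classical results.
\begin{itemize}
\item G{\aa}rding (1959): if $p$ is hyperbolic with respect to $\bar e$ and if $Y$ is in the connected component of $\bar e$ in $\{p\ne0\}$, then $p(X+iY)\ne0$ for every real $X$.
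\item Nuij (1968): among the homogeneous polynomials of a given degree, those which are strictly hyperbolic with respect to $\bar e$ form an open set, which is dense in the set of hyperbolic ones.
\end{itemize}

\hd{Theorem 5.2} If $P$ is stable, then $e^{-\mathcal{L}}P$ is stable.

\hd{Proof.} Let $n$ be the degree of $P$; we may assume $n\ge2$. Fix $e\in C$. Since $e^{-\mathcal{L}}$ is injective, Hurwitz's theorem allows us to replace $P$ and $\mathcal{L}$ by approximations.

\emph{Reduction.} The homogeneous part $P_n$ of top degree is the limit of $\rho^{-n}P(\rho\,\cdot)$ as $\rho\to\infty$. So it is stable, and it does not vanish on $C$. The map $x\mapsto x+\delta(\sum_jx_j^1)e$ sends $\overline C\setminus\{0\}$ into $C$ when $\delta>0$. Composing $P$ with it, we may assume that $P_n$ does not vanish on $\overline C\setminus\{0\}$.

The homogenization $p(x_0,x)=x_0^nP(x/x_0)$ is hyperbolic with respect to $\bar e=(0,e)$. By Nuij's theorem we may perturb it so that it is strictly hyperbolic and still does not vanish on $\{0\}\times(\overline C\setminus\{0\})$. Finally we replace $\mathcal{L}$ by $\mathcal{L}_\varepsilon=\mathcal{L}+\varepsilon D_e^2$ with $\varepsilon>0$. For $t\ge0$ put
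$$p_t=\exp(-tx_0^2\mathcal{L}_\varepsilon)\,p,\qquad Q_t=p_t(1,\cdot)=e^{-t\mathcal{L}_\varepsilon}Q_0 .$$
The polynomial $p_t$ is homogeneous of degree $n$ and agrees with $p$ on the hyperplane $x_0=0$. In particular it does not vanish on $\{0\}\times C$. By G{\aa}rding's theorem, $Q_t$ is stable whenever $p_t$ is hyperbolic. So it is enough to show that $p_t$ is strictly hyperbolic for all $t\ge0$.

\emph{The first multiple zero.} Suppose not. By openness there is a smallest $T>0$ for which $p_T$ is not strictly hyperbolic. It is still hyperbolic, as a limit. So there is a real $X\notin\R\bar e$ such that $\tau\mapsto p_T(X+\tau\bar e)$ has a multiple zero at $0$. This $X$ is not in the hyperplane $x_0=0$, where $p_T=p$. We may therefore take $X=(1,x)$.

Let $H$ be the nonzero homogeneous part of lowest degree of $z\mapsto Q_T(x+z)$, and let $m$ be its degree. As the limit of $\rho^{-m}Q_T(x+\rho z)$ when $\rho\downarrow0$, it is stable. Thus $H(e)\ne0$, so $m$ is the multiplicity of the above zero and $m\ge2$. Changing the sign of $p$ if necessary, we assume $H(e)>0$.

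We now go slightly back in time. As $\rho\downarrow0$,
$$\rho^{-m}Q_{T-\rho^2}(x+\rho z)=e^{\mathcal{L}_\varepsilon}\big[\rho^{-m}Q_T(x+\rho\,\cdot)\big](z)\ \longrightarrow\ (e^{\mathcal{L}_\varepsilon}H)(z).$$
Hence $e^{\mathcal{L}_\varepsilon}H$ is stable, and
$$(e^{\mathcal{L}_\varepsilon}H)(\tau e)=H(e)\,\tau^m+(\mathcal{L}_\varepsilon H)(e)\,\tau^{m-2}+\cdots$$
has only real zeros. Their sum is $0$, so the sum of their squares is $-2(\mathcal{L}_\varepsilon H)(e)/H(e)$. This shows that $(\mathcal{L}_\varepsilon H)(e)\le0$.

On the other hand, by part 2 of Proposition 5.1, the quadratic form $H_2=D_e^{m-2}H/(m-2)!$ is stable. It is positive at $e$, hence on $C$. Since $\mathcal{L}_\varepsilon H$ is homogeneous of degree $m-2$, part 3 gives
$$(\mathcal{L}_\varepsilon H)(e)=\mathcal{L}_\varepsilon H_2=\mathcal{L}H_2+2\varepsilon H_2(e)>0 .$$
This contradiction proves the theorem.

\hd{Corollary 5.3} The function $F$ defined by (\ref{F}) is a locally uniform limit of stable polynomials. Consequently it satisfies (\ref{ray}).

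\hd{Proof.} Let $F_0$ be the function (\ref{F}) for $J=0$, and let $\lambda_1<\lambda_2<\cdots$ be the positive zeros of the Bessel function of order $N/2-1$. The product formula for this function gives
$$F_0(x)=\prod_{j\in V}\prod_{l\ge1}\Big(1-\frac{q(x_j)}{\lambda_l^2}\Big).$$
Let $P_k$ be the partial product over $l\le k$. Take $u\in\R^N$ and $y\in\Lambda$. If $q(u+iy)$ is real, then $u$ is $q$-orthogonal to $y$, so $q(u)\le0$ and $q(u+iy)=q(u)-q(y)<0$. Thus $P_k$ is stable. Moreover $\prod_l(1+r^2/\lambda_l^2)=\int e^{r\sigma^1}d\sigma\le e^r$ for $r\ge0$. So for complex $x$ we have $|P_k(x)|\le\exp\sum_j\|x_j\|$, where $\|\cdot\|$ is the Hermitian norm.

Let $\gamma_{ab}^\alpha=\gamma_{ba}^\alpha$ be independent standard normal variables, indexed by the pairs $\{a,b\}$ and by $\alpha\le N$. Define a random vector $\xi$ of the complexification of $E$ by
$$\xi_a=\sum_{b\ne a}\sqrt{J_{ab}}\,(i\gamma_{ab}^1,\gamma_{ab}^2,\ldots,\gamma_{ab}^N).$$
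For a polynomial $P$ we have $\mathbb{E}\,P(x+\xi)=(e^{-\mathcal{L}}P)(x)$. In the integral defining $F_0$, averaging over $\xi$ inserts the factor
$$\exp\Big(\frac12\sum_{\{a,b\}}J_{ab}\|\sigma_a+\sigma_b\|^2\Big)=\exp\Big(\sum_{\{a,b\}}J_{ab}(1+\sigma_a\cdot\sigma_b)\Big).$$
Hence $\mathbb{E}\,F_0(x+\xi)$ is a positive multiple of $F(x)$. By dominated convergence it is the locally uniform limit of the polynomials $e^{-\mathcal{L}}P_k$, which are stable by Theorem 5.2. The derivatives converge as well, so (\ref{ray}) follows from part 1 of Proposition 5.1.

\section{References}
\rf{Aizenman, M. and Simon, B.} (1980) `Local Ward identities and the decay of correlations in ferromagnets.' \emph{Comm. Math. Phys.} \textbf{77}, 137--143.

\rf{arXiv:2612.44175} (2026) `Lee--Yang circle theorem for the $O(D)$ model.' Preprint.

\rf{arXiv:2612.50609} (2026) `A multicomponent Lee--Yang theorem.' Preprint.

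\rf{Br\"and\'en, P.} (2007) `Polynomials with the half-plane property and matroid theory.' \emph{Adv. Math.} \textbf{216}, 302--320.

\rf{Ding, J., Huang, F. and Yang, P.} (2026) `Exponential decay for the two-dimensional Heisenberg model.' arXiv:2611.04908.

\rf{Dunlop, F.} (1976) `Correlation inequalities for multicomponent rotators.' \emph{Comm. Math. Phys.} \textbf{49}, 247--256.

\rf{Dunlop, F.} (1979) `Zeros of the partition function and Gaussian inequalities for the plane rotator model.' \emph{J. Statist. Phys.} \textbf{21}, 561--572.

\rf{Fr\"ohlich, J. and Rodriguez, P.-F.} (2012) `Some applications of the Lee--Yang theorem.' arXiv:1205.6643.

\rf{Fr\"ohlich, J., Simon, B. and Spencer, T.} (1976) `Infrared bounds, phase transitions and continuous symmetry breaking.' \emph{Comm. Math. Phys.} \textbf{50}, 79--95.

\rf{Garban, C. and de Montgolfier, N.} (2026) `Small perturbations of the $2d$ classical Heisenberg model.' arXiv:2610.16824.

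\rf{G{\aa}rding, L.} (1959) `An inequality for hyperbolic polynomials.' \emph{J. Math. Mech.} \textbf{8}, 957--965.

\rf{Ginibre, J.} (1970) `General formulation of Griffiths' inequalities.' \emph{Comm. Math. Phys.} \textbf{16}, 310--328.

\rf{Hammersley, J. M.} (1957) `Percolation processes: lower bounds for the critical probability.' \emph{Ann. Math. Statist.} \textbf{28}, 790--795.

\rf{Kunz, H., Pfister, C.-E. and Vuillermot, P.-A.} (1976) `Inequalities for some classical spin vector models.' \emph{J. Phys. A} \textbf{9}, 1673--1683.

\rf{Lebowitz, J. L.} (1974) `GHS and other inequalities.' \emph{Comm. Math. Phys.} \textbf{35}, 87--92.

\rf{Lieb, E. H.} (1980) `A refinement of Simon's correlation inequality.' \emph{Comm. Math. Phys.} \textbf{77}, 127--135.

\rf{Lieb, E. H. and Sokal, A. D.} (1981) `A general Lee--Yang theorem for one-component and multicomponent ferromagnets.' \emph{Comm. Math. Phys.} \textbf{80}, 153--179.

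\rf{Newman, C. M.} (1975) `Inequalities for Ising models and field theories which obey the Lee--Yang theorem.' \emph{Comm. Math. Phys.} \textbf{41}, 1--9.

\rf{Nuij, W.} (1968) `A note on hyperbolic polynomials.' \emph{Math. Scand.} \textbf{23}, 69--72.

\rf{OpenAI} (2026) `Exponential decay in two-dimensional classical $O(n)$ models.' Preprint, \texttt{github.com/openai/math}.

\rf{Rivasseau, V.} (1980) `Lieb's correlation inequality for plane rotors.' \emph{Comm. Math. Phys.} \textbf{77}, 145--147.

\rf{Simon, B.} (1980) `Correlation inequalities and the decay of correlations in ferromagnets.' \emph{Comm. Math. Phys.} \textbf{77}, 111--126.

\end{document}
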